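# Burns–Krantz rigidity without convexity or pseudoconvexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^d$ be any bounded domain, and let $p\in\partial\Omega$ be a $C^{1,\gamma}$ point or, more generally, satisfy an interior Dini condition. We prove that a holomorphic self-map of $\Omega$ with $f(z)=z+o(|z-p|^3)$ is the identity. For automorphisms, $o(|z-p|^2)$ suffices. This proves the Burns–Krantz conjecture for bounded pseudoconvex domains of finite type, using neither pseudoconvexity nor finite type. Under an interior cone condition of half-angle $\theta$, the corresponding exponents are $1+\pi/\theta$ and $1+\pi/(2\theta)$. All four exponents are sharp.

## 1. Introduction

Throughout, $\Omega\subset\mathbb C^d$ is a bounded domain of diameter $D$, $f:\Omega\to\Omega$ is holomorphic, and $f^n$ is its $n$-th iterate. We write $B(w,\rho)$ for an open Euclidean ball and $\mathbb D$ for the unit disc.

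Cartan's uniqueness theorem says that $f=\mathrm{id}$ if $f(a)=a$ and $f'(a)=\mathrm{Id}$ at some $a\in\Omega$. The boundary problem asks for which $m$ the condition
$$f(z)=z+o(|z-p|^m)\qquad\text{as } z\to p\in\partial\Omega \tag{1}$$
forces $f=\mathrm{id}$.

### Previous results

Burns and Krantz [BK] proved that $m=3$ suffices on smooth strongly pseudoconvex domains, and that this is optimal. Huang [H2] showed that strong pseudoconvexity at $p$ is enough. He also treated convex domains of finite type, with $m$ greater than five times the line type at $p$. The *Burns–Krantz conjecture* ([H1, p. 312], [Z, Conjecture 1.3]) asserts that on a pseudoconvex domain of finite type some $m$, depending on the geometry at $p$, suffices.

Zimmer [Z, Theorem 1.5] obtained $m=4$ for all convex domains with $C^2$ boundary. The best results on general convex domains are due to Lou, Qiao, Wang and Zhong [LQWZ]. They obtain $m=3$ at Dini-smooth points, assuming (1) only nontangentially. At an arbitrary boundary point they obtain every $m>1+2\pi/\Theta_p$, where $\Theta_p$ is the supremum of the openings of sectors, in complex lines, that lie in the open tangent cone. The exponent $3$ is also known at nonsmooth points of some special domains, such as the polydisc [Zw] and certain complex ellipsoids [Ch]. These three papers give further references, including work of Gentili–Migliorini, Fornæss–Rong and Ng–Rong.

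For automorphisms, some finite $m$ suffices on pseudoconvex domains with real analytic boundary, by Baouendi–Ebenfelt–Rothschild [BER] and Lamel–Mir [LM]. Zimmer [Z, Theorem 1.13] obtained $m>4d+2+\sqrt\kappa A/\sin\theta$ under an interior cone condition of half-angle $\theta$. His result assumes an invariant complete Kähler metric with sectional curvature bounded by $\kappa$ in absolute value and length element at most $A|dz|/\operatorname{dist}(z,\partial\Omega)$.

### New results

We remove the hypotheses of convexity, pseudoconvexity, finite type and curvature.

Let $p\in\partial\Omega$ and let $\nu$ be a unit vector. We say that $\Omega$ satisfies the *interior Dini condition* at $p$ in direction $\nu$ if
$$\{p+x:\ 0<|x|<r_0,\ \operatorname{Re}\langle x,\nu\rangle>|x|\,\sigma(|x|)\}\subset\Omega \tag{2}$$
for some $r_0\in(0,1]$ and some nondecreasing $\sigma:(0,1]\to[0,\infty)$ with $\int_0^1\sigma(\tau)\,d\tau/\tau<\infty$. This holds if $\partial\Omega$ is $C^{1,\gamma}$ or Dini-smooth near $p$. It also holds if $p$ lies on the boundary of a ball contained in $\Omega$.

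**Theorem 1.** *Let $\Omega$ be any bounded domain satisfying the interior Dini condition at $p$. If $f(z)=z+o(|z-p|^3)$ as $z\to p$, then $f=\mathrm{id}$. If $f$ is an automorphism, then $f(z)=z+o(|z-p|^2)$ suffices.*

In particular, the Burns–Krantz conjecture holds for bounded domains, with $m=3$ at every boundary point.

**Theorem 2.** *Let $\Omega$ be any bounded domain that contains a cone*
$$\{p+x:\ 0<|x|<r_0,\ \operatorname{Re}\langle x,\nu\rangle>|x|\cos\theta\},\qquad 0<\theta\le\pi/2,$$
*with vertex $p\in\partial\Omega$. If (1) holds with $m=1+\pi/\theta$, then $f=\mathrm{id}$. If $f$ is an automorphism, then $m=1+\pi/(2\theta)$ suffices.*

In none of these four statements can $o$ be replaced by $O$, for any $d$ or $\theta$ (Section 8). In all four, (1) can be weakened to a condition on one sequence of balls:

> $(C_m)$ There are $c>0$ and $x_j\downarrow0$ such that $B_j=B(p+x_j\nu,\,cx_j)\subset\Omega$ and $\sup_{B_j}|f-\mathrm{id}|=o(x_j^m)$.

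The method also gives new endpoint results for convex domains.

**Theorem 3.** *Let $\Omega$ be bounded and convex, and let $p\in\partial\Omega$.*

*(a) If $\Omega$ contains a planar sector $\{p+\lambda\nu:0<|\lambda|<r_0,\ |\arg\lambda|<\theta\}$ with $0<\theta\le\pi/2$, then the conclusions of Theorem 2 hold.*

*(b) If $\Omega$ contains a disc $\{a+\zeta(p-a):\zeta\in\mathbb D\}$, then the conclusions of Theorem 1 hold. In particular, they hold at every boundary point of the unit ball of every complex norm on $\mathbb C^d$.*

Letting $2\theta\uparrow\Theta_p$ in (a) recovers the nonsmooth theorem of [LQWZ]. Part (b) covers polydiscs and all convex complex ellipsoids.

**Corollary 4.** *Let $M,M'\subset\mathbb C^d$, $d\ge2$, be compact connected smooth real hypersurfaces without boundary. Two smooth CR diffeomorphisms $M\to M'$ with the same $2$-jet at some point of $M$ are equal.*

No nondegeneracy or type condition is imposed at that point.

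### The main inequality

These results follow from a quantitative form of Cartan's theorem. For $\varepsilon>0$ put
$$E_\varepsilon=\Big\{w\in\Omega:\ \text{for some }\rho>0,\ B(w,\rho)\subset\Omega\ \text{ and }\sup_{B(w,\rho)}|f-\mathrm{id}|\le\varepsilon\rho\Big\}.$$
For $E\subset\Omega$ and $z\in\Omega$ put
$$\omega(z,E)=\inf\{-u(z):\ u\text{ plurisubharmonic on }\Omega,\ u\le0,\ u|_E\le-1\}\in[0,1].$$
For the rest of the paper, set
$$s=1\ \text{ if $f$ is an automorphism},\qquad s=2\ \text{ otherwise}.$$

**Theorem 5.** *For every bounded domain $\Omega$, every holomorphic $f:\Omega\to\Omega$, every $\varepsilon>0$ and every $z\in\Omega$,*
$$\omega(z,E_\varepsilon)^s\,|f(z)-z|\le10^5D\,\varepsilon .$$

The idea is as follows. On $E_\varepsilon$, orbits of length about $1/\varepsilon$ are exponentially well approximated by polynomials in the time variable $n$. Hence a linear combination of iterates whose coefficients annihilate polynomials is very small on $E_\varepsilon$. It is also bounded on all of $\Omega$, so its smallness propagates. The inequalities of Markov and Bernstein let us expand $f-\mathrm{id}$ in such combinations. Time $0$ is an endpoint of a forward orbit but the midpoint of a two-sided orbit, and this accounts for the two values of $s$.

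**Sources of ideas.** The use of bounded iterates is Cartan's. Deducing boundary rigidity from a quantitative uniqueness theorem is the strategy of [Z] and [LQWZ]. Such inequalities were proved for the disc by Christodoulou and Short [CS], and for convex domains in [LQWZ]. Finite-difference estimates like those in Section 2 occur in averaging theory for near-identity maps; see Gelfreich and Vieiro [GV]. The inequalities in Section 3 go back to Ehlich–Zeller [EZ], Rivlin–Cheney [RC] and Paturi [P]. Combining polynomial approximation with the two-constants theorem is the Bernstein–Siciak method for separately analytic functions [S].

## 2. Orbits are nearly polynomial

For an integer $N\ge1$ let
$$I=\{0,\dots,N\}\ \text{ if }s=2,\qquad I=\{-N,\dots,N\}\ \text{ if }s=1 .$$
In both cases, $f^n$ is a holomorphic self-map of $\Omega$ for every $n\in I$.

**Lemma 6.** *Suppose that $N\varepsilon\le1/60$ and $w\in E_\varepsilon$. For every integer $k\ge1$ there is a $\mathbb C^d$-valued polynomial $P$ of degree less than $k$ such that*
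$$|f^n(w)-P(n)|\le De^{-k}\qquad(n\in I).$$

*Proof.* Put $L=\#I-1\le2N$. If $k>L$, interpolate exactly. So assume $k\le L$. Let $\rho\le D$ be a radius for $w$ as in the definition of $E_\varepsilon$.

*Step 1: the orbit stays near $w$.* We claim that
$$|f^n(w)-w|\le|n|\varepsilon\rho\le\rho/60\qquad(n\in I). \tag{3}$$
For $n\ge0$ this follows by induction. Suppose now that $f$ is an automorphism and $|y-w|\le\rho/60$. The map $x\mapsto y-(f(x)-x)$ sends the closed ball $\overline{B(y,\varepsilon\rho)}\subset B(w,\rho)$ into itself. By Brouwer's theorem it has a fixed point, which is $f^{-1}(y)$. So $|f^{-1}(y)-y|\le\varepsilon\rho$, and induction gives (3) for $n<0$.

*Step 2: finite differences.* Define holomorphic maps $h_j:\Omega\to\mathbb C^d$ by
$$h_0(z)=z-w,\qquad h_{j+1}=h_j\circ f-h_j .$$
For $0\le j\le k$ let $\rho_j=\rho\,(1-\frac j{2k})$ and $M_j=\sup_{B(w,\rho_j)}|h_j|$. Put $R=1/(2k\varepsilon)$, so that $R\ge15$.

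Let $j<k$ and $z\in B(w,\rho_{j+1})$. For complex $|\lambda|<R$, the point $z+\lambda(f(z)-z)$ lies in $B(w,\rho_j)$. The map
$$\lambda\longmapsto h_j\big(z+\lambda(f(z)-z)\big)-h_j(z)$$
is therefore holomorphic and bounded by $2M_j$ on $|\lambda|<R$, and it vanishes at $0$. The Schwarz lemma at $\lambda=1$ gives $|h_{j+1}(z)|\le2M_j/R$. Thus $M_{j+1}\le4k\varepsilon M_j$, and
$$|h_k|\le K:=(4k\varepsilon)^kD\quad\text{on }B(w,\rho/2). \tag{4}$$

*Step 3: interpolation.* Let $n_0=\min I$ and $b_j=f^{n_0+j}(w)$ for $0\le j\le L$. Write $\Delta b_j=b_{j+1}-b_j$. Then $\Delta^kb_j=h_k(b_j)$, so (3) and (4) give $|\Delta^kb_j|\le K$ for $0\le j\le L-k$.

Let $Q$ be the polynomial of degree less than $k$ with $Q(j)=b_j$ for $0\le j<k$, and put $r_j=b_j-Q(j)$. Then $\Delta^ir_0=0$ for $i<k$, and $|\Delta^kr_j|\le K$. Summing $i$ times gives $|\Delta^{k-i}r_j|\le\binom jiK$. Taking $i=k$, we get
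$$|r_j|\le\binom LkK\le\Big(\frac{eL}k\Big)^k(4k\varepsilon)^kD\le(8eN\varepsilon)^kD\le e^{-k}D,$$
because $8e^2<60$. Take $P(n)=Q(n-n_0)$. ∎

## 3. Discrete Markov and Bernstein inequalities

We use three classical facts [BE, §5.1]. If $Q$ is a real polynomial of degree at most $k$ and $|Q|\le1$ on $[-1,1]$, then:

- $|Q'(x)|\le k^2$ for $|x|\le1$ (Markov);
- $|Q'(x)|\le k/\sqrt{1-x^2}$ for $|x|<1$ (Bernstein);
- $|Q(x)|\le(2|x|)^k$ for real $|x|\ge1$ (Chebyshev).

**Lemma 7.** *Let $k\ge1$. If $P$ is a real polynomial of degree at most $k$ with $|P|\le1$ on $I$, then*
$$|P(1)-P(0)|\le28k^s/N .$$

*Proof.* The left side is at most $2$. So we may assume that $k^s\le N/14$, and also that $P\ne0$.

*Case $s=2$.* Let $S=\max_{[0,N]}|P|$. Markov's inequality gives $|P'|\le2k^2S/N\le S/7$ on $[0,N]$. Every point of $[0,N]$ is within distance $1$ of $I$, so $S\le1+S/7$. Hence $S\le2$ and $|P(1)-P(0)|\le4k^2/N$.

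*Case $s=1$.* Let $Q(x)=P(x)(1-x^2/N^2)^k$. This polynomial has degree at most $3k$, and $|Q|\le1$ on $I$. Put
$$S=\max_{[-N,N]}|Q|=|Q(x_0)|,\qquad A=\max_{[-N/2,N/2]}|P|>0 .$$
Chebyshev's inequality gives $|P|\le4^kA$ on $[-N,N]$. Therefore
$$(3/4)^kA\le S\le4^kA\,(1-x_0^2/N^2)^k .$$
So $x_0$ belongs to the interval $J=\{x:1-x^2/N^2\ge3/16\}$. This interval contains $[0,1]$, since $N\ge14$. On $J$, Bernstein's inequality gives
$$|Q'(x)|\le\frac{3kS}{\sqrt{N^2-x^2}}\le\frac{7kS}N\le\frac S2 .$$
There is an integer between $0$ and $x_0$ (inclusive) within distance $1$ of $x_0$. Hence $S\le1+S/2$, that is, $S\le2$. Since $Q(0)=P(0)$,
$$|P(1)-P(0)|\le|Q(1)-Q(0)|+|P(1)-Q(1)|\le\frac{14k}N+\frac k{N^2}\le\frac{15k}N .\qquad∎$$

**Lemma 8.** *For each $k\ge1$ there are real numbers $c_{k,n}$, $n\in I$, such that*
$$\sum_{n\in I}|c_{k,n}|\le\frac{28k^s}N,\qquad\sum_{n\in I}c_{k,n}P(n)=P(1)-P(0) \tag{5}$$
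*for every $\mathbb C^d$-valued polynomial $P$ of degree at most $k$. For $k\ge N$ we may, and do, take $c_{k,1}=1$, $c_{k,0}=-1$, and all other coefficients zero.*

*Proof.* Consider the subspace of $\ell^\infty(I;\mathbb R)$ formed by the restrictions of real polynomials of degree at most $k$. By Lemma 7, the functional $(a_n)\mapsto a_1-a_0$ has norm at most $28k^s/N$ on this subspace. By Hahn–Banach it extends to $\ell^\infty(I;\mathbb R)$ with the same norm. The coefficients of the extension satisfy (5) for real polynomials, and hence for $\mathbb C^d$-valued ones. The last assertion is clear. ∎

## 4. Proof of Theorem 5

Fix $z\in\Omega$ and write $\omega=\omega(z,E_\varepsilon)$. The assertion is trivial if $\omega=0$ or $\varepsilon>1/60$. Otherwise let $N=\lfloor1/(60\varepsilon)\rfloor$. Then $N\ge1$, $N\varepsilon\le1/60$ and $1/N\le120\varepsilon$.

Define holomorphic maps $\Omega\to\mathbb C^d$ by
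$$G_k=\sum_{n\in I}c_{k,n}f^n,\qquad H_k=G_{2k}-G_k .$$
Since $G_k=f-\mathrm{id}$ for $k\ge N$, we have
$$f-\mathrm{id}=G_1+\sum_{k=1,2,4,8,\dots}H_k, \tag{6}$$
where only finitely many terms are nonzero.

Applying (5) to constants gives $\sum_nc_{k,n}=0$. Hence $G_k=\sum_nc_{k,n}(f^n-\mathrm{id})$. As $|f^n-\mathrm{id}|\le D$, it follows that
$$|G_1|\le\frac{28D}N,\qquad|H_k|\le A_k:=\frac{140Dk^s}N\qquad\text{on }\Omega. \tag{7}$$

Now let $w\in E_\varepsilon$, and let $P$ be the polynomial from Lemma 6. The coefficients $c_{2k,n}-c_{k,n}$ annihilate $P$ by (5). Thus
$$|H_k(w)|=\Big|\sum_{n\in I}(c_{2k,n}-c_{k,n})\big(f^n(w)-P(n)\big)\Big|\le A_ke^{-k}. \tag{8}$$

If $H_k\not\equiv0$, then $u=k^{-1}\log(|H_k|/A_k)$ is plurisubharmonic. By (7) and (8), $u\le0$ on $\Omega$ and $u\le-1$ on $E_\varepsilon$. So $u(z)\le-\omega$. In all cases, therefore,
$$|H_k(z)|\le A_ke^{-k\omega}. \tag{9}$$

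For $s\in\{1,2\}$ we have $k^se^{-k\omega}\le3\int_{k/2}^kx^{s-1}e^{-x\omega}\,dx$. Hence
$$\sum_{k=1,2,4,\dots}k^se^{-k\omega}\le3\int_0^\infty x^{s-1}e^{-x\omega}\,dx=3\omega^{-s}.$$
Combining this with (6), (7), (9) and $\omega\le1$, we obtain
$$|f(z)-z|\le\frac{28D}N+\frac{420D}{N\omega^s}\le\frac{448\cdot120\,D\varepsilon}{\omega^s}\le\frac{10^5D\varepsilon}{\omega^s}.\qquad∎$$

## 5. Rigidity along one analytic disc

The disc in the next proposition is arbitrary. It need not be proper, extremal, or continuous up to the boundary.

**Proposition 9.** *Let $\varphi:\mathbb D\to\Omega$ be holomorphic and let $0<\eta<1$. Suppose that there are $t_j\in(0,1)$ with $t_j\to1$, and positive numbers $\varepsilon_j=o((1-t_j)^s)$, such that*
$$\varphi\big([t_j,\ t_j+\eta(1-t_j)]\big)\subset E_{\varepsilon_j}.$$
*Then $f=\mathrm{id}$.*

*Proof. Step 1: $f$ fixes the disc pointwise.* Let $\Sigma=[0,\eta/2]$. The slit disc $\mathbb D\setminus\Sigma$ is regular for the Dirichlet problem. So there is a continuous function $v$ on $\overline{\mathbb D}$, harmonic on $\mathbb D\setminus\Sigma$, with $v=1$ on $\Sigma$ and $v=0$ on $\partial\mathbb D$. It is positive in $\mathbb D$. Comparison with a multiple of $\log(1/|\xi|)$ on $1/2<|\xi|<1$ gives a constant $a=a(\eta)>0$ such that
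$$v(\xi)\ge a(1-|\xi|^2)\qquad(\xi\in\mathbb D).$$

Let $T_j(\xi)=(\xi+t_j)/(1+t_j\xi)$. For $x\in\Sigma$,
$$0\le T_j(x)-t_j=\frac{x(1-t_j^2)}{1+t_jx}\le\eta(1-t_j).$$
Thus $\varphi(T_j(\Sigma))\subset E_{\varepsilon_j}$.

Let $u\le0$ be plurisubharmonic on $\Omega$ with $u\le-1$ on $E_{\varepsilon_j}$. The maximum principle on $\mathbb D\setminus\Sigma$ gives $u\circ\varphi\circ T_j+v\le0$ on $\mathbb D$. Consequently, for every $\zeta\in\mathbb D$,
$$\omega(\varphi(\zeta),E_{\varepsilon_j})\ge v(T_j^{-1}(\zeta))\ge a\,\frac{(1-|\zeta|^2)(1-t_j^2)}{|1-t_j\zeta|^2}\ge\frac a4(1-|\zeta|^2)(1-t_j).$$
Theorem 5 now gives
$$|f(\varphi(\zeta))-\varphi(\zeta)|\le10^5D\Big(\frac4{a(1-|\zeta|^2)}\Big)^s\frac{\varepsilon_j}{(1-t_j)^s}\longrightarrow0 .$$
Hence $f\circ\varphi=\varphi$.

*Step 2: the differential at $\varphi(0)$ is the identity.* (Huang [H2, Theorem 2.2] also passes from a fixed disc to the identity, under further hypotheses.) Put $A(\zeta)=f'(\varphi(\zeta))$. By Step 1, $A(\zeta)^n=(f^n)'(\varphi(\zeta))$. For each fixed $\zeta$, these powers are bounded for $n\ge0$ by Cauchy's estimate. So the eigenvalues of $A(\zeta)$ lie in $\overline{\mathbb D}$, and
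$$h(\zeta)=d-\operatorname{Re}\operatorname{tr}A(\zeta)$$
is a nonnegative harmonic function on $\mathbb D$.

Cauchy's estimate also gives $\|f'(w)-\mathrm{Id}\|\le\varepsilon$ for $w\in E_\varepsilon$. Hence $h(t_j)\le d\,\varepsilon_j=o(1-t_j)$. By Harnack's inequality,
$$h(0)\le\frac{1+t_j}{1-t_j}\,h(t_j)\longrightarrow0 .$$
Thus every eigenvalue of $A(0)$ equals $1$. Since the powers of $A(0)$ are bounded, it has no nontrivial Jordan block, so $A(0)=\mathrm{Id}$. Cartan's theorem at $\varphi(0)$ gives $f=\mathrm{id}$. ∎

**Proposition 10.** *Let $p\in\partial\Omega$, $|\nu|=1$, $b>0$ and $0<\alpha\le1$. Suppose that a holomorphic map $\varphi:\mathbb D\to\Omega$ satisfies*
$$\varphi(t)=p+b(1-t)^\alpha\nu+o((1-t)^\alpha)\qquad\text{as }t\uparrow1 . \tag{10}$$
*If $f$ satisfies $(C_m)$ with $m=1+s/\alpha$, then $f=\mathrm{id}$.*

*Proof.* Let $c$, $x_j$ and $B_j$ be as in $(C_m)$. Then $c\le1$, because $p\notin\Omega$. Choose positive numbers $\varepsilon_j=o(x_j^{s/\alpha})$ with
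$$\sup_{B_j}|f-\mathrm{id}|\le\varepsilon_j\,cx_j/2 .$$
Using the radius $\rho=cx_j/2$, we see that $B(p+x_j\nu,\,cx_j/2)\subset E_{\varepsilon_j}$.

For large $j$ define $t_j\in(0,1)$ by $b(1-t_j)^\alpha=x_j$. Then $\varepsilon_j=o((1-t_j)^s)$. Put $\eta=c/4$. For $t\in[t_j,t_j+\eta(1-t_j)]$ we have $(1-\eta)x_j\le b(1-t)^\alpha\le x_j$. By (10), uniformly for such $t$,
$$|\varphi(t)-p-x_j\nu|\le(\eta+o(1))x_j<cx_j/2$$
once $j$ is large. So Proposition 9 applies. ∎

## 6. Proofs of Theorems 1, 2 and 3

In each of these theorems, $\Omega$ contains $B(p+x\nu,cx)$ for some $c>0$ and all small $x>0$:

- In Theorem 1, take $c=1/2$ and use $\sigma(0+)=0$.
- In Theorem 2, take $c=\sin\theta$.
- In Theorem 3, put $\nu=(a-p)/|a-p|$ in case (b). In both cases some ball $B(p+x_0\nu,cx_0)$ lies in $\Omega$, and by convexity so do its contractions towards $p$.

Hence (1) implies $(C_m)$. By Proposition 10, it remains to find a disc satisfying (10) with the appropriate $\alpha$.

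**Theorems 2 and 3(a).** Let $\alpha=2\theta/\pi$ and
$$\varphi(\zeta)=p+b(1-\zeta)^\alpha\nu,\qquad 0<b<r_0/2 .$$
Since $|\arg(1-\zeta)^\alpha|<\theta$, this disc lies in the given cone or sector. The exponent $1+s/\alpha$ equals $1+\pi/\theta$ for $s=2$ and $1+\pi/(2\theta)$ for $s=1$. ∎

**Theorem 3(b).** Take $\varphi(\zeta)=p+(1-\zeta)(a-p)$ and $\alpha=1$. For the unit ball of a norm, take $a=0$. ∎

**Theorem 1.** For $\operatorname{Re}\lambda>0$ define
$$q(\lambda)=48\int_0^1\frac\lambda{\lambda+\tau}\,\frac{\sigma(\tau)}\tau\,d\tau,\qquad\psi(\lambda)=\lambda(1-q(\lambda)).$$
Since $|\lambda/(\lambda+\tau)|\le1$, the function $q$ is holomorphic, and $q(\lambda)\to0$ as $\lambda\to0$ by dominated convergence. Choose $b>0$ so small that
$$|q(\lambda)|\le\tfrac12,\qquad3|\lambda|<r_0,\qquad\sigma(2|\lambda|)<\tfrac16$$
whenever $\operatorname{Re}\lambda>0$ and $|\lambda|<2b$.

For such $\lambda=x+iy$ we have
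$$\operatorname{Re}\psi(\lambda)=x(1-\operatorname{Re}q(\lambda))+y\operatorname{Im}q(\lambda).$$
The first term satisfies
$$x(1-\operatorname{Re}q(\lambda))\ge\frac x2>\frac{3x^2\sigma(2|\lambda|)}{|\lambda|}.$$
For the second term, restricting the integral to $2|\lambda|\le\tau\le3|\lambda|$ gives
$$y\operatorname{Im}q(\lambda)=48y^2\int_0^1\frac{\sigma(\tau)}{|\lambda+\tau|^2}\,d\tau\ge\frac{3y^2\sigma(2|\lambda|)}{|\lambda|}.$$
Adding these and using $0<|\psi(\lambda)|\le2|\lambda|<r_0$, we get
$$\operatorname{Re}\psi(\lambda)>3|\lambda|\,\sigma(2|\lambda|)\ge|\psi(\lambda)|\,\sigma(|\psi(\lambda)|).$$
By (2), the map $\varphi(\zeta)=p+\psi(b(1-\zeta))\nu$ sends $\mathbb D$ into $\Omega$. It satisfies (10) with $\alpha=1$, so the exponent is $1+s$. ∎

## 7. Proof of Corollary 4

Composing one map with the inverse of the other, we obtain a smooth CR diffeomorphism $F:M\to M$ with the $2$-jet of the identity at some $p\in M$. We must show that $F=\mathrm{id}$.

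By the Jordan–Brouwer theorem, $M$ bounds a bounded domain $\Omega$, and $\mathbb C^d\setminus\overline\Omega$ is connected. The Hartogs–Bochner theorem states that every smooth CR function on $M$ extends to a function smooth on $\overline\Omega$ and holomorphic in $\Omega$. Let $f$ and $g$ be the extensions of $F$ and $F^{-1}$.

We first check that $f$ is an automorphism of $\Omega$. For $w\notin\overline\Omega$, the Brouwer degree $\deg(f,\Omega,w)$ is zero, since it is locally constant off $M$ and vanishes for large $w$. The fibre $f^{-1}(w)$ is a compact analytic subset of $\Omega$, hence finite, and each of its points has positive local degree. So the fibre is empty. Thus $f$, and likewise $g$, maps $\overline\Omega$ into itself.

The differentials of $f$ and $g$ are complex linear on $\overline\Omega$. Hence $g\circ f$ and $f\circ g$ are holomorphic in $\Omega$. They equal the identity on $M$, and so on $\overline\Omega$. In particular $f$ and $g$ are open maps on $\Omega$. They therefore send $\Omega$ into the interior of $\overline\Omega$, which is $\Omega$.

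The Taylor polynomials of $f-\mathrm{id}$ at $p$ are holomorphic polynomials. Suppose that there is a nonzero homogeneous term of degree at most $2$, and take the one of lowest degree. Evaluating along curves in $M$ through $p$ shows that it vanishes on the real hyperplane $T_pM$. This is impossible for a nonzero holomorphic polynomial. So $f(z)=z+O(|z-p|^3)$, and the automorphism case of Theorem 1 gives $f=\mathrm{id}$. ∎

## 8. Sharpness

The first two examples come from the classical self-maps $W\mapsto W+1/W$ and $W\mapsto W+i$ of the half-plane $\mathbb H=\{\operatorname{Re}W>0\}$; compare [BK] and [LQWZ]. The second of these maps is an automorphism.

**The exponents in Theorem 1.** Let $\Omega$ be the ball $\{|z|^2<\operatorname{Re}z_1\}$, let $p=0$, and write $z=(z_1,z')$. The coordinates $W=1/z_1-1$ and $w=z'/z_1$ identify $\Omega$ with $\{\operatorname{Re}W>|w|^2\}$. Applying the two maps to $W$ and fixing $w$ gives the self-map
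$$z\mapsto\frac z{1+z_1^2/(1-z_1)}=z+O(|z|^3)$$
and the automorphism
$$z\mapsto\frac z{1+iz_1}=z+O(|z|^2).$$
Neither is the identity.

**The exponents in Theorem 2.** Let $\alpha=2\theta/\pi$ and $G=\{0<|\lambda|<1,\ |\arg\lambda|<\theta\}$. The map $\Phi(\lambda)=\lambda^{-1/\alpha}-\lambda^{1/\alpha}$ is a biholomorphism $G\to\mathbb H$. For large $W\in\mathbb H$,
$$\Phi^{-1}(W)=W^{-\alpha}\chi(1/W),$$
where $\chi$ is holomorphic near $0$ and $\chi(0)=1$.

The two half-plane maps multiply $W$ by $1+O(|W|^{-2})$ and $1+O(|W|^{-1})$, respectively. Conjugating by $\Phi$ therefore gives a nonidentity self-map and a nonidentity automorphism of $G$, of the forms
$$\lambda+O(|\lambda|^{1+\pi/\theta})\qquad\text{and}\qquad\lambda+O(|\lambda|^{1+\pi/(2\theta)}).$$
Extend them by the identity in the other variables to $G\times\mathbb D^{d-1}$. This domain contains the cone of Theorem 2 with $p=0$, $\nu=(1,0,\dots,0)$ and $r_0=1$.

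**Some condition at $p$ is needed.** The bounded planar domain $\{1/\log(W+2):W\in\mathbb H\}$ has a cusp at $0$. On it, $W\mapsto W+i$ induces a nonidentity automorphism of the form $z+O(e^{-1/|z|})$. Also, the exponent $3$ can fail at a $C^1$ boundary point [LQWZ, Example 6.2]. At such a point, Theorem 2 shows that every $m>3$ suffices.

**Boundedness cannot simply be dropped.** On $\{\operatorname{Re}z_1>0\}\subset\mathbb C^2$, the automorphisms $(z_1,z_2)\mapsto(z_1,z_2+z_1^k)$ are tangent to the identity at $0$ to arbitrarily high order.
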